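# Horseshoes for parabolic renormalization with several critical points

Claude

*Autonomous unpublished manuscript*

## Abstract

Parabolic renormalization sends a holomorphic map with a parabolic fixed point to its upper horn map. When the immediate basin contains a single simple critical point, Inou and Shishikura proved that the iterates converge to a universal fixed point. With several critical points, invariant classes are known, but the dynamics of the operator on them is not. We determine this dynamics for all orbits of bounded type.

For every $k$, the operator has horseshoes made of maps that act on their immediate basin as a composition of $k$ unicritical maps. They are coded by the bounded sequences in $\mathbb Z^{k-1}$. Orbits with the same code converge to each other exponentially, and the unstable sets have complex dimension $k-1$. Every orbit of bounded type converges exponentially to one of these horseshoes. This classifies the periodic points. In particular, for each $k\ge2$ there are infinitely many fixed points with exactly $k$ critical values.

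## 1. Introduction

### 1.1. Classical results

Let $f$ be holomorphic on an open subset of $\mathbb C$, with $f(z)=z+az^2+\dots$ near $0$. We call $f$ *simple* if $a\ne0$. In that case let $A_f$ be its immediate basin, $\Phi_f$ its extended attracting Fatou coordinate, and $\Psi_f$ its extended repelling Fatou parametrization.

The horn map $\Phi_f\circ\Psi_f$ descends by $E(w)=e^{2\pi iw}$ to a map that extends holomorphically at $0$. Restrict it to the component of its domain containing $0$, and normalize $\Psi_f$ so that the derivative at $0$ is $1$. The result is the *parabolic renormalization* $\mathcal Rf$. It is defined up to linear conjugacy. When comparing simple maps we normalize them as $z+z^2+\dots$.

Our starting point is a theorem of Chéritat and Le Meur [CL, Complement 1.9 and §7]. Lanford and Yampolsky [LY, Proposition 3.16] had proved it under a continuity assumption.

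**Theorem 1.1.** *Suppose that two maps with parabolic points, possibly with several petals, are conformally conjugate on invariant immediate basins. Choose attracting Fatou coordinates that correspond under the conjugacy. Then the upper horn maps differ by precomposition with a conformal isomorphism between their domains, which fixes the upper end.*

If $A_f$ is simply connected and contains one critical point, the conjugacy class of $f|A_f$ depends only on the local degree. This gives Shishikura's invariant class [Sh], [LY]. For local degree two, Inou and Shishikura [IS] kept only part of the covering structure, showed that $\mathcal R$ enlarges that part, and deduced exponential convergence to a fixed point. Yang [Y] built such a class in degree three, and Chéritat [C] in every finite degree. Dudko, Lim and Lyubich [DLL] proved rigidity of the attractor of neutral quadratic renormalization.

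With several critical points, $f|A_f$ has moduli, and these change under renormalization. Theorem 1.1 was proposed in [CL] as a step towards understanding this case. Chéritat and Roesch [CR] constructed multicritical invariant classes. Dudko, Luo and Zhang [DLZ] proved compactness for the sector renormalizations of polynomials of Zakeri type. To our knowledge, no convergence theorem for $\mathcal R$, and no fixed point, was known with more than one critical value.

### 1.2. First statement: the horseshoes

**Definition 1.2.** A simple map $f$ is *admissible* if $A_f$ is simply connected and $f:A_f\to A_f$ is proper. We write $\deg f$ for the degree of this restriction. An *orbit* is a sequence of admissible maps with $f_{n+1}=\mathcal Rf_n$. It has *bounded type* if the set of critical points and critical values of $f_n|A_{f_n}$ has bounded hyperbolic diameter in $A_{f_n}$.

If $f$ is admissible and $\mathcal Rf$ is simple, then $\mathcal Rf$ is admissible (Lemma 2.3). Periodic orbits have bounded type.

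**Definition 1.3.** Let $\mathbf d=(d_0,\dots,d_{k-1})$ with $d_j\ge2$. An admissible map $f$ has *type* $\mathbf d$ if $f|A_f=q_{k-1}\circ\dots\circ q_0$, where $q_j$ is a proper map of degree $d_j$ between conformal discs with a single critical point $c_j$. We put $v_j=q_{k-1}\circ\dots\circ q_j(c_j)$.

For a given $\mathbf d$ the decomposition is unique (§3.1). The $v_j$ need not be distinct.

**Definition 1.4.** A map $f$ of type $\mathbf d$ is *fully renormalizable* if $\mathcal Rf$ is simple and $\deg\mathcal Rf=\deg f$. Let $\Sigma$ then be a component of $E^{-1}(A_{\mathcal Rf})$, and define integers $m_j$ by $\Phi_f(v_j)\in\Sigma+m_j$. The *symbol* of $f$ is
$$m=(m_0,\dots,m_{k-1})\in\mathbb Z^k/\mathbb Z(1,\dots,1)\simeq\mathbb Z^{k-1}.$$

Lemmas 2.2 and 2.3 show that the $m_j$ exist. They also show that $\mathcal Rf$ has the type obtained by listing the $d_j$ in order of increasing $km_j+j$. Along an orbit, types are always passed on by this rule.

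**Theorem 1.5.** *Fix a type $\mathbf d$ and a finite set $\mathcal A$ of symbols.*

1. *For every sequence $(m^n)_{n\in\mathbb Z}$ in $\mathcal A$, there is exactly one orbit $(f_n)_{n\in\mathbb Z}$ of bounded type such that $f_0$ has type $\mathbf d$ and $f_n$ has symbol $m^n$.*
2. *There are $C,r>0$ and $\theta<1$ with the following property. Let $(f_n)_{n\ge0}$ and $(g_n)_{n\ge0}$ be orbits of bounded type with all symbols in $\mathcal A$, and with $f_0,g_0$ of type $\mathbf d$. If their symbols agree for $0\le n<N$, where $N\le\infty$, then*
$$\sup_{|z|<r}|f_n(z)-g_n(z)|\le C(\theta^n+\theta^{N-n})\qquad(1\le n\le N).$$

The constants do not depend on $f_0$ and $g_0$, and no regularity of the boundaries of their basins is required. We call the set of orbits in part 1 a *horseshoe*.

To describe the unstable direction, consider the polynomials
$$P_\lambda=Q_{k-1}\circ\dots\circ Q_0,\qquad Q_j(z)=\lambda_j\frac{(1+z)^{d_j}-1}{d_j},\qquad \prod_j\lambda_j=1 .$$
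Let $\mathcal H_{\mathbf d}$ be the set of $\lambda$ such that $P_\lambda$ is simple and has all its critical points in its immediate basin. It is a complex manifold of dimension $k-1$.

**Complement 1.6.**

1. *For every sequence $(m^n)_{n\ge0}$ in $\mathcal A$, exactly one $P_\lambda$ with $\lambda\in\mathcal H_{\mathbf d}$ generates an orbit of bounded type with these symbols.*
2. *For every sequence $(m^n)_{n<0}$ in $\mathcal A$ and every $\lambda\in\mathcal H_{\mathbf d}$, there is exactly one orbit $(f_n)_{n\le0}$ with these symbols such that $f_0$ is conjugate to $P_\lambda$ on its immediate basin. It depends holomorphically on $\lambda$. Any two such orbits approach each other exponentially as $n\to-\infty$.*

### 1.3. Second statement: global attraction

Compositions of unicritical maps are very special among admissible maps. Nevertheless they govern all orbits of bounded type.

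**Theorem 1.7.** *Let $(f_n)_{n\ge0}$ be any orbit of bounded type. For some $n_0$, the map $f_{n_0}$ has some type $\mathbf d$, all $f_n$ with $n\ge n_0$ are fully renormalizable, and their symbols take finitely many values. Consequently $(f_n)$ converges exponentially to an orbit in one of the horseshoes.*

**Corollary 1.8.** *The admissible periodic points of $\mathcal R$ are exactly the maps that Theorem 1.5 associates to periodic sequences of types and symbols. They form a countable set. For each $k\ge2$, infinitely many of them are fixed points with exactly $k$ critical values.*

We do not treat unbounded symbols, nor near-parabolic perturbations. By Proposition 4.2, an orbit with finitely many symbols has bounded type unless the diameters in Definition 1.2 grow at least doubly exponentially. We leave the following open.

**Question 1.9.** Can such growth occur? Does Theorem 1.5 extend to all sequences in $\mathbb Z^{k-1}$?

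### 1.4. Examples

- For $k=1$ there is one symbol, and the horseshoe is the unicritical fixed point of degree $d_0$.
- For $\mathbf d=(2,2)$, Theorem 1.5 gives a full shift on any finite subset of $\mathbb Z$. The fixed point with symbol $0$ is the unicritical one of degree four. The fixed point with any other symbol has two critical values.
- Let $f$ be a cubic polynomial with two distinct critical points in its immediate basin, and suppose its orbit has bounded type. The proof of Theorem 1.7 shows that the eventual type is $(2)$ or $(2,2)$. If both critical points survive, the degree therefore rises from three to four.

### 1.5. Structure of the paper

Section 2 describes how horn maps cover the plane. Its first lemmas are in the spirit of [E] and [CR], and we claim no novelty for them. Section 3 sets up the parameter spaces. Section 4 contains the main estimate: the basin of $\mathcal Rf$ has bounded hyperbolic area in the domain of $\mathcal Rf$. This gives a priori bounds, and it also shows that $\mathcal R$ enlarges a truncated covering structure. Section 5 proves Theorem 1.5 and Complement 1.6 by a graph transform. Section 6 proves Theorem 1.7 and Corollary 1.8.

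The idea of truncating the covering structure comes from [IS] and [C]. Deducing contraction from the Schwarz lemma is a familiar strategy in renormalization; see [AL]. Compositions of unicritical maps play a similar role in Smania's theory of multimodal maps [Sm].

Hyperbolic metrics have curvature $-1$. The letters $C,c$ denote positive constants that may change from line to line. We use freely the standard asymptotics of Fatou coordinates and their holomorphic dependence on the map; see [CL, §2], [LY] and [C]. We also use the following fact [CJY]:

$(*)$ For a proper map $\mathbb D\to\mathbb D$ of degree at most $D$, the components of the preimage of $\{|z|\le 1/2\}$ have hyperbolic diameter at most $C(D)$.

## 2. Models and their horn maps

### 2.1. Models

A *model* of degree $D\ge2$ is a self-map of the upper half-plane $\mathbb H$ of the form
$$B(z)=z+\sum_{l=1}^{D-1}\frac{a_l}{b_l-z},\qquad a_l>0,\quad b_l\in\mathbb R\text{ distinct},$$
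taken up to affine conjugacy.

Let $g$ be a proper self-map of a conformal disc, with a Fatou coordinate that maps some forward invariant domain conformally onto a right half-plane. Then $g$ is conjugate to a model. Indeed, with its Denjoy–Wolff point at $\infty$, it reads $\alpha z+\beta+\sum a_l/(b_l-z)$ with $\alpha\ge1$. The hyperbolic distance between consecutive points of an orbit tends to $0$, which forces $\alpha=1$ and $\beta=0$. In particular every admissible map has a model.

**Lemma 2.1.** *Let $B_1,B_2$ be models of the same degree. Let $Y\subset\mathbb H$ be a simply connected, forward $B_1$-invariant domain. Suppose that $Y$ contains a petal and $K\cup B_1^{-1}(K)$, where $K$ is a closed Jordan disc with all critical values of $B_1$ in its interior. Then any univalent $\eta:Y\to\mathbb H$ with $\eta\circ B_1=B_2\circ\eta$ extends to a conformal conjugacy.*

*Proof.* Counting degrees, $B_2^{-1}(\eta(K))=\eta(B_1^{-1}(K))$. This set is connected, so $\eta(K)$ contains all critical values of $B_2$. Thus $\eta$ identifies the two branched coverings over $K$ and $\eta(K)$. There are no further branch points, so the identification extends over $Y$ and $\eta(Y)$. This extends $\eta$ to $B_1^{-1}(Y)$.

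Repeating the argument gives a univalent $\eta:\mathbb H\to\mathbb H$ with completely invariant image. The induced map between the orbit cylinders $\mathbb C/\mathbb Z$ is onto by Picard's theorem. Hence $\eta$ is onto. ∎

A model has a parabolic point at $\infty$ whose repelling axes are real. Let $\Phi:\mathbb H\to\mathbb C$ be the attracting Fatou coordinate. Let $\Psi:\mathbb H\to\mathbb H$ be the repelling parametrization of the negative axis, normalized to be real on the real line. The map $\tilde h=\Phi\circ\Psi$ descends by $E$ to $h:\mathbb D\to\mathbb C$, with $h^{-1}(0)=\{0\}$ and $h'(0)\ne0$.

By Theorem 1.1, if $f$ has model $B$ then
$$\mathcal Rf=h\circ\psi^{-1},\qquad\psi:\mathbb D\to\mathbb C\text{ univalent}.$$

### 2.2. Chains

Both $\Phi$ and $\Psi$ are branched coverings: every point of the target has a disc neighbourhood whose preimage components are mapped properly. For $\Phi$ this follows from $\Phi=\Phi\circ B^n-n$. For $\Psi$, pull a small disc back along the orbit $\Psi(w-n)$. The pullbacks are disjoint, so they have bounded degree. After shrinking the disc they have bounded hyperbolic diameter, by $(*)$. They therefore end up in the repelling petal, where $\Psi$ is invertible.

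Consider any decomposition $B=q_{k-1}\circ\dots\circ q_0$ into proper maps $q_j:\mathbb H_j\to\mathbb H_{j+1}$ between copies of $\mathbb H$, with $j\in\mathbb Z/k$. For $t=kn+j$ with $0\le j<k$, put
$$\Psi_t(w)=q_{j-1}\circ\dots\circ q_0(\Psi(w+n))\in\mathbb H_j.$$

**Lemma 2.2.** *Let $\Sigma\subset\mathbb C$ be a simply connected domain disjoint from its integer translates. Let $\hat\Sigma$ be a component of $\tilde h^{-1}(\Sigma)$, and put $\Sigma_t=\Psi_t(\hat\Sigma)$.*

*The $\Sigma_t$ are discs, those in the same $\mathbb H_j$ are disjoint, and the restrictions $q_j:\Sigma_t\to\Sigma_{t+1}$ are proper. The map $\tilde h:\hat\Sigma\to\Sigma$ is isomorphic to the composition, in order of increasing $t$, of those restrictions that have a critical point. In particular it is proper. Its degree is at most $D$ if the $q_j$ are unicritical.*

*Proof.* The set $\Sigma_{kn}$ is a component of $\Phi^{-1}(\Sigma+n)$, and $\Sigma_t$ is a component of $q_j^{-1}(\Sigma_{t+1})$. This gives disjointness and properness. Hence each critical point of a factor lies in at most one $\Sigma_t$.

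For large $n$, the map $\Phi:\Sigma_{kn}\to\Sigma+n$ is therefore an unbranched covering, hence an isomorphism. So all the $\Sigma_t$ are discs. For very negative $n$, the map $\Psi:\hat\Sigma+n\to\Sigma_{kn}$ is likewise unbranched, hence an isomorphism. ∎

We will need the next lemma for maps that are holomorphic on only part of their domain.

**Lemma 2.3.** *Let $\psi:\mathbb D\to\mathbb C$ be a topological embedding, holomorphic near $0$, such that $f=h\circ\psi^{-1}$ fixes $0$ with multiplier $1$. Let $A$ be the immediate basin of an attracting petal of $f$. Then $A$ is simply connected and $f:A\to A$ is proper. It is described by Lemma 2.2, with $\Sigma$ a lift of $A$ by $E$. If $\psi$ is holomorphic, $A$ contains a critical point.*

*Proof.* Let $Y_0$ be the petal, and let $Y_{n+1}$ be the component of $f^{-1}(Y_n)$ containing $Y_n$. By Lemma 2.2 and induction, $Y_n$ is a simply connected subset of $\mathbb C^*$. So is $A=\bigcup Y_n$. Since $A$ is a component of $f^{-1}(A)$, Lemma 2.2 applies to it. In the holomorphic case $f|A$ is conjugate to a model, so its degree is at least two. ∎

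In general, give $A$ the complex structure pulled back from the petal by the iterates of $f$. If the degree is at least two, then $A$ is hyperbolic, because $f$ has no fixed point in it. We again obtain a model, which we call *the model of $f$*. The new complex structure is the standard one near any point along whose orbit $f$ is holomorphic.

**Lemma 2.4.** *In Lemma 2.3, suppose $\psi$ is holomorphic. Let $K\subset A$ be a closed Jordan disc containing all critical values of $f$ in its interior, and let $y$ be a point of $K$ closest to $0$. The branch of $f^{-1}$ fixing $0$, continued along $[0,y]$, ends at a point of $A$.*

*Proof.* Let $\gamma$ be a simple arc from $0$ to $\partial K$ in $A\setminus K$ that starts along the attracting axis. Its lift by this branch starts in the petal, so it stays in $A$.

The sphere minus $K$ is a disc with two marked points, $0$ and $\infty$. Any two simple arcs from $0$ to its boundary that avoid $\infty$ are isotopic, if the endpoint may slide on $\partial K$. Lift an isotopy from $\gamma$ to $[0,y]$. This is possible because $f$ is a covering over $\mathbb C^*\setminus\operatorname{int}K$. The lifted endpoint moves continuously in $f^{-1}(A)$, so it remains in $A$. ∎

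## 3. Parameter spaces

Fix a type $\mathbf d$, and put $D=\prod d_j$.

### 3.1. Models of a given type

The monodromy of a model around the boundary is a $D$-cycle. Such a cycle preserves only one partition into blocks of a given size. So a decomposition of type $\mathbf d$ is unique when it exists.

Normalize each $\mathbb H_j$ so that $c_j=i$ and the parabolic cycle is at $\infty$. Then $q_j=\alpha_j\circ g_{d_j}$, where $\alpha_j$ is a real affine map, and $g_d(z)=z/d+O(1/z)$ is the conjugate of $z^d$ fixing $i$ and $\infty$. The composition is a model exactly when the affine maps $z\mapsto\alpha_j(z/d_j)$ compose to the identity.

Put $u_j=q_j(c_j)=\alpha_j(i)$. It follows that $(u_0,\dots,u_{k-2})$ identifies the models of type $\mathbf d$ with $\mathbb H^{k-1}$. Define
$$\rho(B)=\max_{j\le k-2}\operatorname{dist}(u_j,i),$$
with $\rho=0$ if $k=1$. The sets $\{\rho<t\}$ are connected and relatively compact.

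We have $\operatorname{dist}(u_{k-1},i)\le C(1+\rho)$ and $\operatorname{dist}(z,i)\le\operatorname{dist}(q_j(z),u_j)+C$. Hence:

**(3.1)** The critical points and critical values of $B$ lie within distance $C(1+\rho)$ of $i$. The preimage of the ball of radius $T$ about $i$ lies in the ball of radius $T+C(1+\rho)$.

Conversely, by the Schwarz lemma, $\rho$ is at most the diameter of the critical set. So for these models, bounded type means that $\rho$ is bounded.

### 3.2. The complex structure

Write $\mathcal H=\mathcal H_{\mathbf d}$. It is open in $\{\prod\lambda_j=1\}$, and it contains the parameter $\lambda_*$ of the unicritical polynomial $((1+z)^D-1)/D$.

For $\lambda\in\mathcal H$ the immediate basin is completely invariant, and $P_\lambda$ has type $\mathbf d$. The Julia set is locally connected [DH], hence a Jordan curve. It moves holomorphically with $\lambda$ [MSS].

**Proposition 3.2.** *The map sending $\lambda\in\mathcal H$ to the model of $P_\lambda$ is a homeomorphism onto $\mathbb H^{k-1}$.*

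*Proof.* It is continuous because the basins move continuously.

*Injectivity* (see [GGP] for a more general statement). Suppose two parameters have the same model. The conjugacy between the bounded basins, and a Böttcher conjugacy between the unbounded ones, can be chosen to fix $0$. They then agree on the Julia set. Connected Julia sets of geometrically finite polynomials are conformally removable [LMMN, Theorem 9.2]. So the conjugacy is affine. It fixes $0$ and $-1$, hence is the identity. The same applies in each intermediate plane, so the parameters are equal.

*Properness.* Suppose the models of a sequence of parameters converge. The uniformizations $\varphi_j:\mathbb H_j\to\mathbb C^*$ of the basins send $i$ to $-1$. Along a subsequence they converge to nonvanishing maps, each univalent or constant. Since $\lambda_j=-d_j\varphi_{j+1}(u_j)$, the parameters converge to some $\lambda$.

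If the limit $\varphi_0$ were constant, $-1$ would be a superattracting fixed point of $P_\lambda$. For nearby parameters it would then be attracted to an attracting fixed point, which is false. So $\varphi_0(\mathbb H)$ is a connected subset of the Fatou set containing all critical points. Every immediate basin at $0$ contains a critical point, so there is only one, and $\lambda\in\mathcal H$.

Invariance of domain completes the proof. ∎

From now on we identify a model of type $\mathbf d$ with its parameter $\lambda$. Unless stated otherwise, we normalize attracting Fatou coordinates by $\Phi(v_0)=0$. Put $L(\lambda)=(\Phi(v_j))_{1\le j<k}$.

**Lemma 3.3.** *The holomorphic map $L$ has discrete fibres. A continuous map $F$ from a complex Banach manifold to $\mathcal H$ is holomorphic whenever $L\circ F$ is.*

*Proof.* Let $\lambda$ be close to $\lambda_0$, with $L(\lambda)=L(\lambda_0)$. The critical values of $\Phi_\lambda$ and $\Phi_{\lambda_0}$ lie in the same discrete set. So near a critical point of $\Phi_{\lambda_0}$, the map $\Phi_\lambda$ has one critical value, hence one critical point, of the same degree.

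Therefore $\Phi_\lambda^{-1}\circ\Phi_{\lambda_0}$ continues from a very large petal (one whose Fatou image contains right, upper and lower half-planes) over any prescribed compact part of the basin. It is close to the identity there. By Lemma 2.1 and Proposition 3.2, $\lambda=\lambda_0$.

Thus $L$ is locally finite. The coordinates of $F$ are then continuous roots of monic polynomials with holomorphic coefficients, so they are holomorphic. ∎

### 3.3. Points and sections

Let $h_\lambda=\mathcal RP_\lambda:W_\lambda\to\mathbb C$. It is holomorphic in both variables. When using §2 we identify $W_\lambda$ with $\mathbb D$. Let $W_\lambda(R)$ be the hyperbolic ball of radius $R$ about $0$ in $W_\lambda$.

The conjugacy between $P_\lambda$ and its model extends to the boundary. So $W_\lambda$ is a Jordan domain, bounded by the projection of one of the two arcs of the Julia set issuing from $0$. The motion of the Julia set is a conjugacy, and $\mathcal H$ is simply connected. Hence $\partial W_\lambda$ moves holomorphically over $\mathcal H$.

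A *point* is a pair $x=(\lambda,\psi)$, where $\psi(w)=w+O(w^2)$ is univalent on $W_\lambda$. It represents the map
$$f_x=h_\lambda\circ\psi^{-1}.$$
If $f$ has model $\lambda$, then $\mathcal Rf=f_x$ for a unique point $x=(\lambda,\psi)$. Definition 1.4 depends only on $x$, so we may speak of the symbol of $x$.

Suppose $x$ has symbol $m$. By Lemmas 2.2 and 2.3, for a suitable representative of $m$,
$$c_j\in\Sigma_{t_j},\qquad t_j=km_j+j.$$
The model $\lambda'$ of $f_x$ has the permuted type; primes will refer to that type. We write $\mathcal Rx=(\lambda',\psi')$ for the point that represents $\mathcal Rf_x$.

A *section of radius* $R\le\infty$ over an open set $U\subset\mathcal H$ is a holomorphic function $s(\lambda)(w)$ on $\{\lambda\in U,\ w\in W_\lambda(R)\}$, such that each $s(\lambda)$ is univalent and equal to $w+O(w^2)$. It is *full* if $R=\infty$. By Koebe's theorem, the sections of a given radius form a compact set for locally uniform convergence.

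**Lemma 3.4.** *There is a compact connected set $\mathcal T$ of full sections over $\mathcal H$ such that every point lies on one of them.*

*Proof.* Parametrize $\partial W_\lambda$ by a Riemann map of $W_{\lambda_*}$ followed by the motion. By [BR], this parametrization has a quasiconformal extension $\chi_\lambda:\mathbb D\to W_\lambda$. Along any sufficiently small complex disc of parameters, it can be chosen holomorphic in $\lambda$.

Let $\nu$ be a Beltrami coefficient outside $\mathbb D$. Let $F$ be a quasiconformal map of the sphere fixing $\infty$, with the coefficient of $\chi_\lambda$ in $\mathbb D$ and with coefficient $\nu$ outside. Define $s_\nu(\lambda)=F\circ\chi_\lambda^{-1}$, normalized by an affine map.

This map is univalent. It depends only on the boundary values of $\chi_\lambda$, because a quasiconformal self-map of $\mathbb D$ fixing the boundary extends quasiconformally by the identity. As in Bers's simultaneous uniformization, $s_\nu$ is holomorphic in $\lambda$ and continuous in $\nu$. Let $\mathcal T$ be the closure of the family $(s_\nu)$.

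If $\psi(W_\lambda)$ is a bounded quasidisc, then $\psi\circ\chi_\lambda$ extends quasiconformally to the sphere, so $\psi=s_\nu(\lambda)$ for some $\nu$. Such maps $\psi$ are dense. ∎

**Lemma 3.5.** *Let $(\lambda_0,\psi_0)$ be a point with symbol $m$. There is a closed Jordan disc $K\subset W_{\lambda_0}$ with the following property. Let $\lambda$ be close to $\lambda_0$, and let $\psi=w+O(w^2)$ be holomorphic and close to $\psi_0$ near $K$. Extend $\psi|K$ in any way to a topological embedding of $W_\lambda$.*

*Then $f=h_\lambda\circ\psi^{-1}$ is simple, and has degree $D$ on its immediate basin and symbol $m$. Its model $\lambda'$ does not depend on the extension, and is a holomorphic function of $(\lambda,\psi)$.*

*Proof.* Let $f_0=h_{\lambda_0}\circ\psi_0^{-1}$. In $A_{f_0}$, choose a closed disc containing the critical values in its interior. Choose a compact connected set $K_1\subset A_{f_0}$ that meets a small petal and contains a neighbourhood of this disc and of its preimage in $A_{f_0}$. Take $K$ so large that $\psi_0(\operatorname{int}K)$ contains $0$ and the forward orbit of $K_1$.

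Consider the points whose $f$-orbit stays in $\psi(\operatorname{int}K)$ and enters the petal. Let $Y_f$ be the component of this set containing the petal. It is forward invariant, independent of the extension, and simply connected by the maximum principle. For small perturbations it contains $K_1$. So the degree is at least $D$, hence equal to $D$ by Lemma 2.2, and the symbol is $m$.

Now let $(\lambda_n,\psi_n)\to(\lambda,\psi)$, with arbitrary extensions, giving maps $f_n$ with models $B_n$. Every compact subset of $Y_f$ lies in $Y_{f_n}$ for large $n$. The uniformizing maps $Y_{f_n}\to\mathbb H$ are holomorphic, so $\rho(B_n)$ is bounded.

Along a subsequence, $B_n\to B$, and these maps converge to a map $Y_f\to\mathbb H$ that semiconjugates $f$ to $B$. It is nonconstant because $B$ has no fixed point, so it is univalent. By Lemma 2.1, $B$ is the model of $f$. This proves both independence of the extension and continuity.

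Finally, the coordinates of $L(\lambda')$ are differences of values of $\Phi_f$ at critical values of $h_\lambda$. They are holomorphic in $(\lambda,\psi)$, so Lemma 3.3 applies. ∎

### 3.4. Centres

Fix a representative of a symbol $m$, and put $t_j=km_j+j$. Consider a model of type $\mathbf d$, and a normalization of $\Phi$ for which all $\Phi(v_j)$ are integers. Lift the half-line $i[0,\infty)$ by the branch of $\tilde h^{-1}$ defined near $+i\infty$. Let $w_0$ be the endpoint of the lift, and put $z_t=\Psi_t(w_0)$. We call the model an *$m$-centre* if, for some such normalization, $c_j=z_{t_j}$ for every $j$.

**Lemma 3.6.** *There is exactly one $m$-centre $\lambda^m$. A point $x=(\lambda,\psi)$ has symbol $m$ and $f_x$ has the unicritical model $\lambda'_*$ if and only if $\lambda=\lambda^m$.*

*Proof.* Given an $m$-centre, define $\Theta$ on the discs $\mathbb H_j$ by $\Theta=k\Phi$ on $\mathbb H_0$ and $\Theta\circ q_j=\Theta+1$. Then $\Theta(z_t)=t$. For $\ell\in\mathbb Z$, let $Y_j^\ell$ be the component of $\{\operatorname{Re}\Theta>\ell-\frac12\}$ in $\mathbb H_j$ that contains a petal. These sets obey four rules.

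- For $\ell>\max t_j$, the map $\Theta$ identifies $Y_j^\ell$ with a half-plane.
- The branch of $\Theta^{-1}$ on the petal extends to the quarter-plane $\{\operatorname{Re}>\ell-\frac12,\ \operatorname{Im}>0\}$. For $t\ge\ell$ with $t\equiv j \pmod k$, the point $z_t\in Y_j^\ell$ is the endpoint of the image of $t+i(0,\infty)$.
- The map $q_j:Y_j^{\ell-1}\to Y_{j+1}^\ell$ is an isomorphism if $t_j<\ell-1$. Otherwise it is the $d_j$-fold cover branched over $z_{t_j+1}$.
- The inclusion $Y_j^\ell\subset Y_j^{\ell-1}$ is a lift of the inclusion $Y_{j+1}^{\ell+1}\subset Y_{j+1}^\ell$.

The lift in the last rule is unique up to deck transformations. By descending induction on $\ell$, the rules determine the whole system up to isomorphism. The $Y_j^\ell$ exhaust $\mathbb H_j$, which proves uniqueness.

Conversely, use the rules as a construction. The required lifts exist, since $Y_{j+1}^{\ell+1}$ is simply connected and either omits the branch point or already carries the same branched cover. The increasing unions are simply connected surfaces, joined by unicritical maps of degrees $d_j$. The return map has no fixed point, so the surfaces are hyperbolic. By §2.1 we get a model, and it is an $m$-centre by construction.

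For the last assertion, note that in either case $f_x$ has a single critical value. By Lemma 2.3 it is simple, and this value lies in its immediate basin. Apply Lemma 2.4 to a small round disc about the critical value. It gives $w_0\in\hat\Sigma$, for the lift $\Sigma$ containing $0$.

Now $\tilde h|\hat\Sigma$ has a single critical value, so $w_0$ is its only critical point. Therefore $c_j\in\Sigma_{t_j}$ if and only if $c_j=z_{t_j}$. ∎

## 4. An area estimate and two consequences

### 4.1. The estimate

**Lemma 4.1.** *In Lemma 2.2, let $B$ have type $\mathbf d$. If $\Omega$ is a conformal disc and $F:\Omega\to\hat\Sigma$ is univalent, then*
$$\operatorname{dist}_{\mathbb H}(F(z),F(z'))\le\sqrt{2\pi kD\,\operatorname{dist}_\Omega(z,z')}.$$

*Proof.* Let $V$ be the set of critical values of $h$. The surface $\mathbb C^*\setminus V$ has hyperbolic area at most $2\pi k$. The map $E\circ\tilde h$ is a covering of this surface by an open subset of $\mathbb H$, so it does not decrease hyperbolic lengths. It is at most $D$-to-one on $\hat\Sigma$. Hence $\hat\Sigma$ has area at most $2\pi kD$ in $\mathbb H$.

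Identify $\Omega$ with the strip $|\operatorname{Im}z|<\pi/2$, with $z,z'$ real. The function $u=|F'|/\operatorname{Im}F$ has subharmonic logarithm, so $u^2$ is subharmonic. The mean value inequality on discs of radius $1$ gives
$$\int_{\mathbb R}u^2\,dx\le\frac2\pi\iint u^2\le2\pi kD.$$
Apply the Cauchy–Schwarz inequality on $[z,z']$. ∎

### 4.2. A priori bounds

**Proposition 4.2.** *Let $x=(\lambda,\psi)$ have symbol $m$, and let $\lambda'$ be the model of $f_x$. Then*
$$\rho(\lambda)\le C\bigl(1+\sqrt{\rho(\lambda')}\bigr),$$
*where $C$ depends only on $\mathbf d$ and $m$. The same bound holds for the hyperbolic distance, in the domain of $f_x$, from $0$ to any critical point in $A_{f_x}$.*

*Proof.* Put $T=1+\sqrt{\rho(\lambda')}$. Let $\varphi:\mathbb H\to A_{f_x}$ conjugate the model $B'$ to $f_x$. Let $\tilde\omega:\mathbb H\to\hat\Sigma$ be the lift by $E$ of $\psi^{-1}\circ\varphi$.

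By (3.1), there is a closed ball $K$ with the critical values of $B'$ in its interior, such that $B'^{-1}(K)$ has diameter at most $CT^2$. By Lemma 4.1, the set $X=\tilde\omega(B'^{-1}(K))$ has diameter at most $CT$ in $\mathbb H$. It contains all critical points of $\tilde h|\hat\Sigma$.

We claim that $X$ contains a point $w_*$ with $\operatorname{Im}w_*\ge c$. Let $\zeta$ be a highest point of the lift of $\varphi(K)$ to $\Sigma$. The branch of $\tilde h^{-1}$ at $+i\infty$ is defined on the half-plane above $\zeta$, and commutes with translation by $1$. By Lemma 2.4, and up to an integer translation, it sends the vertical half-line ending at $\zeta$ to a curve ending at a point $w_*\in X$.

Let $w_1$ be the point of this curve over $\zeta+i$. By the Schwarz lemma, $\operatorname{dist}(w_1,w_1+1)\le1$, so $\operatorname{Im}w_1\ge c$. By Lemma 2.2, $\tilde h$ has degree at most $D$ on preimage components of discs of radius $1/2$. So $(*)$ gives $\operatorname{dist}(w_1,w_*)\le C$. This proves the claim, and with it the second assertion.

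Choose $w_j\in\hat\Sigma$ with $\Psi_j(w_j+m_j)=c_j$. These are critical points of $\tilde h$, so they lie in $X$. For $j\le k-2$ we have
$$u_j=\Psi_{j+1}(w_j+m_j),\qquad c_{j+1}=\Psi_{j+1}(w_{j+1}+m_{j+1}).$$
By the Schwarz lemma,
$$\operatorname{dist}(u_j,c_{j+1})\le2\operatorname{diam}X+\operatorname{dist}(w_*+m_j,w_*+m_{j+1})\le CT.\qquad∎$$

**Corollary 4.3.** *The points with symbol $m$ and with $\rho(\lambda')\le t$ form a compact set.*

*Proof.* Take a sequence $x_n$ of such points. By Proposition 4.2 and Koebe's theorem, we may assume that $x_n\to x$ and that the models $B'_n$ converge to some $B'$. By the second bound in Proposition 4.2, we may also assume that the conjugacies $\varphi_n$ converge to a map $\varphi$ from $\mathbb H$ into the domain of $f_x$. It satisfies $f_x\circ\varphi=\varphi\circ B'$.

If $\varphi$ were constant, its value would be a superattracting fixed point of $f_x$. For large $n$ the critical point $\varphi_n(i)$ would then converge to an attracting fixed point, which is false. So $\varphi$ is univalent and omits $0$.

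The iterates of $f_x$ are normal on $\varphi(\mathbb H)$, and this set contains all critical values. By Lemma 2.3 and Vitali's theorem, $f_x$ has a single immediate basin, which contains $\varphi(\mathbb H)$. The degree on it is therefore $D$. The points $\Phi(v_j)-m_j$ lie in a common lift of $\varphi(\mathbb H)$, so the symbol is $m$. By Lemma 3.5, the models of the $f_{x_n}$ converge to that of $f_x$. ∎

### 4.3. Regaining the covering structure

Lemma 3.5 assigns a model $\lambda'$ to $f=h_\lambda\circ\psi^{-1}$ even if $\psi$ is defined on only part of $W_\lambda$. The germ of $\mathcal Rf$ at $0$ is also defined. So we have a germ
$$\psi'=(\mathcal Rf)^{-1}\circ h_{\lambda'},$$
which depends holomorphically on $(\lambda,\psi)$.

**Proposition 4.4.** *Let $X$ be a compact set of points with symbol $m$. There are $R_0,c>0$ with the following property. Let $(\lambda,\psi)$ be sufficiently close to $X$ in the sense of Lemma 3.5, and let $\psi$ be univalent on $W_\lambda(R)$, with $R\ge R_0$. Then $\psi'$ extends univalently to $W_{\lambda'}(cR^2)$.*

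*Proof.* Extend $\psi$ from the closure of $W_\lambda(R-1)$ to a topological embedding of $W_\lambda$. Let $B'$ be the model of $f$. Let $\varphi$ be the homeomorphism from $\mathbb H$ onto the immediate basin that conjugates $B'$ to $f$. Put $\omega=\psi^{-1}\circ\varphi$, so that
$$h_\lambda\circ\omega=\varphi\circ B'.$$

The model $B'$ and the germ of $f$ range over compact families, so all constants below are uniform. For large $C_0$, the set
$$\Pi=\{z\in\mathbb H:(1+|z|)\operatorname{Im}z>C_0\}$$
lies in a very large petal of $B'$. On this petal $\varphi=\Phi_f^{-1}\circ\Phi_{B'}$, by uniqueness of lifts. In particular $\omega(\Pi)$ lies in a fixed small neighbourhood of $0$.

*Step 1: $\varphi$ is holomorphic on $\mathbb H_\epsilon=\{\operatorname{Im}z>\epsilon\}$ for $\epsilon=e^{-cR^2}$.*

Suppose that $\omega(\mathbb H_\epsilon)\subset W_\lambda(R-1)$ for some $\epsilon\le C_0$; this holds for $\epsilon=C_0$. Since $\mathbb H_\epsilon$ is forward invariant, $\varphi$ is holomorphic on it. So $\omega$ is holomorphic on the component $\Omega$ of $B'^{-1}(\mathbb H_\epsilon)$ containing $\mathbb H_\epsilon$. This component is a disc.

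Let $z\notin\Pi$ with $\operatorname{Im}z\ge\epsilon$. Then $|z|\le C_0/\epsilon$. The formula for a model gives
$$\operatorname{Im}B'(\zeta)\ge\Bigl(1+\frac{c}{1+|\zeta|^2}\Bigr)\operatorname{Im}\zeta .$$
So $\Omega$ contains the Euclidean disc of radius $c\epsilon^3$ about $z$. It follows that $\operatorname{dist}_\Omega(z,2iC_0)\le C\log(2+1/\epsilon)$. Lemma 4.1, applied to the lift of $\omega|\Omega$, yields
$$\operatorname{dist}_{W_\lambda}(0,\omega(z))\le C\sqrt{\log(2+1/\epsilon)}\qquad\text{whenever }\operatorname{Im}z\ge\epsilon .$$

If the right side is less than $R-2$, we may decrease $\epsilon$ and keep the inclusion, because $\{\operatorname{Im}z\ge\epsilon/2\}\setminus\Pi$ is compact. The inclusion is also preserved under decreasing limits of $\epsilon$. It therefore holds down to $\epsilon=e^{-cR^2}$.

*Step 2: backward orbits reach the repelling petal of $f$.*

Put $N=1/\epsilon$ and $\delta=\epsilon^{1/4}$. Let $\Psi$ be the repelling parametrization of $B'$. Write $f(z)=z+az^2+\dots$, and put
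$$Z(w)=-\frac1{a\,\varphi(\Psi(w))}.$$

For a suitable constant $C_1$, we have $\Psi(w)\in\Pi$ when $\operatorname{Im}w\ge C_1$ and $\operatorname{Re}w<-N+3$. There $Z(w)=w+O(\log|w|)$, and $Z'$ is bounded.

On the rectangle $|\operatorname{Re}w+N|<3$, $\delta/2<\operatorname{Im}w<C_1+3$, the map $\Psi$ is univalent and
$$\operatorname{Im}\Psi(w)\ge c\delta/\sqrt N>\epsilon.$$
By Step 1, $Z$ is holomorphic and univalent on this rectangle. For $|\operatorname{Re}w+N|<2$ and $\delta<\operatorname{Im}w\le C_1$, Koebe's theorem gives
$$|Z(w)-Z(-N+iC_1)|\le C\delta^{-2}=C\sqrt N .$$

Thus $\varphi\circ\Psi$ maps the half-strip $S=\{|\operatorname{Re}w+N|<2,\ \operatorname{Im}w>\delta\}$ holomorphically into a fixed repelling petal of $f$, of the form $\{\operatorname{Re}Z<|\operatorname{Im}Z|-C\}$.

*Step 3: conclusion.*

For $w\in S$ and $n\ge0$, the point $\varphi(\Psi(w-n))$ is the image of $\varphi(\Psi(w))$ under the $n$-th iterate of the local inverse of $f$. Indeed this holds for large $\operatorname{Im}w$, hence everywhere by uniqueness of lifts.

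Compose $\varphi\circ\Psi$ with the repelling Fatou coordinate of $f$. We obtain a univalent map on $\{\operatorname{Re}w<-N+2,\ \operatorname{Im}w>\delta\}$ that commutes with translation by $-1$. It descends by $E$ to a univalent map on $\{|z|<e^{-2\pi\delta}\}$, whose germ at $0$ is $\psi'$. This disc has hyperbolic radius at least $\log(1/\delta)-C\ge cR^2$ in $\mathbb D\simeq W_{\lambda'}$. ∎

## 5. Proof of Theorem 1.5 and Complement 1.6

Fix $\mathbf d$ and $\mathcal A$. We treat all permutations of $\mathbf d$ at once. Let $C_*$ be the largest of the resulting constants in Proposition 4.2. Choose $M$ such that
$$C_*(1+\sqrt{t+3})<t-1\qquad\text{for all }t\ge M.$$
Put $U(t)=\{\lambda\in\mathcal H:\rho(\lambda)<t\}$. Let $\mathcal S(t,R)$ be the set of sections of radius $R$ over $U(t)$.

### 5.1. The Markov property

**Proposition 5.1.** *Let $s\in\mathcal S(M,\infty)$ and $m\in\mathcal A$. Let $O$ be the set of $\lambda\in U(M)$ such that $(\lambda,s(\lambda))$ has symbol $m$ and $\lambda'\in U'(M+3)$. Then $\lambda\mapsto\lambda'$ is a biholomorphism from $O$ onto $U'(M+3)$, and $O\subset U(M-1)$.*

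*Proof.* The inclusion follows from Proposition 4.2. By Lemma 3.5, $O$ is open and the map is holomorphic. By Corollary 4.3 it is proper. Its target is connected, so it is a finite branched covering. By Lemma 3.6 and Proposition 4.2, the fibre over $\lambda'_*$ is exactly $\{\lambda^m\}$. It remains to show that the derivative at $\lambda^m$ is invertible.

Regard the $Q_j$ as one map $Q$ on the disjoint union of $k$ planes. Let $\tau_0<\dots<\tau_{k-1}$ be the $t_j$ in increasing order. Let $e_l$ be the critical point $-1$ in the plane of index $\tau_l \bmod k$. Define
$$r_l(\lambda)=Q^{\tau_{l+1}-\tau_l}(e_l)-e_{l+1}\qquad(0\le l\le k-2).$$
These functions vanish at $\lambda^m$. We prove that, near $\lambda^m$,
$$|\lambda-\lambda^m|\le C|r(\lambda)|\le C'|\lambda'-\lambda'_*| .$$

*The second inequality.* By Lemma 2.2, the intermediate discs of the model $\lambda'$ are the discs $\Sigma_{\tau_l}$. So the hyperbolic distance in $\Sigma_{\tau_{l+1}}$ between $e_{l+1}$ and $Q^{\tau_{l+1}-\tau_l}(e_l)$ is at most $\rho(\lambda')$. This disc contains $-1$ and omits $0$, so $|r|\le C\rho(\lambda')$ by Koebe's theorem. Also $\rho(\lambda')\le C|\lambda'-\lambda'_*|$, since the basins of parameters near $\lambda'_*$ contain fixed discs about $-1$.

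*The first inequality.* Choose small fixed discs about the points $e_{l+1}$. Postcompose $Q$ with a quasiconformal map supported in these discs that sends $Q^{\tau_{l+1}-\tau_l}(e_l)$ to $e_{l+1}$ and has Beltrami coefficient $O(|r|)$.

The Fatou coordinate shows that each orbit visits each disc at most once. So the modified map has an invariant Beltrami coefficient of size $O(|r|)$. Straighten it, fixing $0,-1,\infty$ in each plane. The fixed point keeps multiplier $1$, and we obtain a parameter $\tilde\lambda$ with
$$|\tilde\lambda-\lambda|\le C|r(\lambda)|,\qquad r(\tilde\lambda)=0.$$
These critical relations imply $L(\tilde\lambda)=L(\lambda^m)$. By Lemma 3.3, $\tilde\lambda=\lambda^m$. ∎

Let $\sigma_{m,s}$ be the inverse of this biholomorphism. Define the *graph transform* $\Gamma_ms$ by
$$\mathcal R(\lambda,s(\lambda))=(\lambda',(\Gamma_ms)(\lambda')),\qquad\lambda=\sigma_{m,s}(\lambda').$$
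The germ of $(\Gamma_ms)(\lambda')$ at $0$ is holomorphic in $\lambda'$, and normalized univalent maps are locally bounded. By Morera's theorem and the identity principle, $\Gamma_ms$ is holomorphic everywhere. So it is a full section over $U'(M+3)$.

### 5.2. Contraction

**Proposition 5.2.** *For large $R$, the maps $\sigma_{m,s}$ and $\Gamma_ms$ extend to all $s\in\mathcal S(M,R)$. They depend holomorphically on $s$, and*
$$\sigma_{m,s}(U'(M+2))\subset U(M-\tfrac12),\qquad\Gamma_ms\in\mathcal S'(M+2,R+2).$$

*Proof.* Let $s_0$ be full, and let $\lambda'_0$ lie in the closure of $U'(M+2)$. Consider the equation
$$\text{the model of }h_\lambda\circ s(\lambda)^{-1}\text{ is }\lambda' .$$
Take $\lambda'$ near $\lambda'_0$, and $s$ near $s_0$ on a large compact set. By Lemma 3.5, Proposition 5.1 and the implicit function theorem, the equation has a unique solution $\lambda$ near $\sigma_{m,s_0}(\lambda'_0)$. It is holomorphic in $(s,\lambda')$. For full $s$ it equals $\sigma_{m,s}(\lambda')$.

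By local uniqueness and compactness, these solutions patch together on a neighbourhood of $\mathcal S(M,\infty)$, for the supremum norm on a single compact set. Any such neighbourhood contains $\mathcal S(M,R)$ when $R$ is large.

Now apply Proposition 4.4, with the compact set $X$ of Corollary 4.3 for $t=M+3$. It defines $\Gamma_ms$ on the balls of radius $cR^2\ge R+2$. Holomorphy follows from that of the germs, as above. ∎

Fix such an $R$. Consider the affine Banach space of bounded holomorphic functions on
$$\{\lambda\in U(M+1),\ w\in W_\lambda(R+1)\}$$
that are equal to $w+O(w^2)$. The restrictions of the elements of $\mathcal S(M+2,R+2)$ form a compact subset $\mathcal K$ of this space. Let $G$ be a small uniform neighbourhood of $\mathcal K$. Its elements restrict to elements of $\mathcal S(M,R)$, since univalence on a smaller ball survives a small uniform perturbation. Thus
$$\Gamma_m:G\to G'\quad\text{is holomorphic, with image in }\mathcal K'.$$

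We use the following form of the Earle–Hamilton theorem [EH]. A bounded open subset of a Banach space carries the Carathéodory–Reiffen metric. This metric dominates a multiple of the norm and is locally bounded above. Holomorphic maps do not expand it. A holomorphic map whose image stays at a positive distance from the complement of its target contracts it by a uniform factor less than $1$.

Let $d_G$ and $d_U$ be the corresponding path distances on $G$ and $U(M)$. There is $\theta_0<1$ such that
$$d_{G'}(\Gamma_ms,\Gamma_m\tilde s)\le\theta_0\,d_G(s,\tilde s),\tag{5.3}$$
$$d_U(\sigma_{m,s}(\lambda'),\sigma_{m,\tilde s}(\tilde\lambda'))\le\theta_0\,d_{U'}(\lambda',\tilde\lambda')+d_G(s,\tilde s).\tag{5.4}$$
The set $\mathcal T$ of Lemma 3.4 is compact and connected in $G$, so it has finite $d_G$-diameter.

### 5.3. Conclusion

An orbit $(f_n)$ with symbols in $\mathcal A$ corresponds to points $x_n=(\lambda_n,\psi_n)$. Here $\lambda_n$ is the model of $f_n$, we have $f_{n+1}=f_{x_n}$, and $x_{n+1}=\mathcal Rx_n$.

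If the orbit has bounded type, then $S=\sup\rho(\lambda_n)$ is finite. Proposition 4.2 gives $S\le C_*(1+\sqrt S)$, so $S<M-1$.

*Proof of Theorem 1.5(2).* Let $(x_n)$ and $(\tilde x_n)$ be two such sequences, with common symbols $m^n$ for $n<N$. We may assume $N$ is finite, since the constants will not depend on it. Choose $s_0,\tilde s_0\in\mathcal T$ passing through $x_0,\tilde x_0$. Put $s_{n+1}=\Gamma_{m^n}s_n$, and define $\tilde s_n$ in the same way.

By Proposition 5.1, $x_n$ lies on $s_n$ and $\lambda_n=\sigma_{m^n,s_n}(\lambda_{n+1})$. The same holds for $\tilde x_n$. By (5.3),
$$d_G(s_n,\tilde s_n)\le C\theta_0^n.$$
Iterating (5.4) backwards from $N$ gives
$$d_U(\lambda_n,\tilde\lambda_n)\le C\theta_0^{N-n}+C\theta_0^n .\tag{5.5}$$

On a fixed small disc, $h_\lambda\circ s(\lambda)^{-1}$ is a bounded holomorphic function of $(\lambda,s)$. It is therefore Lipschitz for these distances. By Corollary 4.3, the second derivative of $f_{x_n}$ at $0$ is bounded away from zero. So the estimate survives the normalization $z+z^2+\dots$. ∎

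*Proof of Theorem 1.5(1).* For uniqueness, apply the estimate on the interval $[-N,N]$ and let $N\to\infty$.

For existence, start with any section of $\mathcal T$ at time $-N$, and transform it forward along the given symbols. Put $\lambda_N=\lambda_*$, and define the earlier $\lambda_n$ by the maps $\sigma$. This gives an orbit segment with the prescribed symbols and with $\rho(\lambda_n)<M-1$. By Corollary 4.3 and a diagonal argument, a subsequence of these segments converges to the required orbit. ∎

*Proof of Complement 1.6.* (1) The polynomials correspond to the section $s_0(\lambda)=\mathrm{id}$. The construction just given, started from this section at time $0$, proves existence. For uniqueness, take $s_0=\tilde s_0$ in (5.4). This gives $d_U(\lambda_0,\tilde\lambda_0)\le C\theta_0^N$ for every $N$.

(2) Take $M$ so large that $\rho(\lambda)<M-1$. By Proposition 4.2, any backward orbit as in the statement has $\rho(\lambda_n)<M-1$ for all $n\le0$.

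Transform sections forward from time $-N$, and pass to a subsequential limit as $N\to\infty$. We obtain full sections with $s_{n+1}=\Gamma_{m^n}s_n$ for all $n<0$. The maps $\sigma$ then produce a backward orbit for each $\lambda$, depending holomorphically on $\lambda$.

Finally apply (5.3) and (5.4) on $[-N,0]$, and let $N\to\infty$. Two backward orbits with the given symbols are at distance at most $C\theta_0^{|n|}d_U(\lambda_0,\tilde\lambda_0)$ at time $n-1$, for every $n\le0$. This proves uniqueness and exponential convergence. ∎

## 6. Proof of Theorem 1.7 and Corollary 1.8

Let $B_n$ be the model of $f_n$, and let $\Delta$ bound the diameters in Definition 1.2. Give $B_0$ the decomposition with a single factor. By Lemmas 2.2 and 2.3, a decomposition of $B_n$ induces one of $B_{n+1}$. Its factors are those restrictions of the factors of $B_n$ to the discs $\Sigma_t$ that have a critical point.

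**The decompositions stabilize.** Each critical point of a factor of $B_n$ lies in at most one $\Sigma_t$. So the total number of critical points of the factors does not increase, and is eventually constant. From then on every factor gives rise to at least one factor. The number of factors is then nondecreasing and bounded, so it too is eventually constant.

Hence for $n\ge n_0$, each factor of $B_{n+1}$ is the restriction of a factor of $B_n$ to a disc $\Sigma_t$ that contains all its critical points.

**The factors are unicritical.** Suppose that a factor of $B_{n_0}$ has two distinct critical points $p,p'$. They persist in a common factor at all later times. Let $\delta_n>0$ be their hyperbolic distance in the source disc $\mathbb H_j$ of that factor of $B_n$.

Both points are images of critical points of $B_n$ under the preceding factors. By the Schwarz lemma, $\delta_n\le\Delta$, and the return map of $\mathbb H_j$ moves $p$ by at most $\Delta$. The image of $p$ lies in $\Sigma_{t+k}$, hence outside $\Sigma_t$.

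The geodesic of $\Sigma_t$ from $p$ to $p'$ has length $\delta_{n+1}\le\Delta$. So it stays within distance $2\Delta$ of $\mathbb H_j\setminus\Sigma_t$. Along it, the inclusion $\Sigma_t\to\mathbb H_j$ contracts by a factor $\kappa(\Delta)<1$. Therefore $\delta_n\le\kappa\,\delta_{n+1}$ for all $n\ge n_0$, which forces $\delta_{n_0}=0$. This is a contradiction.

So $f_{n_0}$ has some type $\mathbf d$, and all $f_n$ with $n\ge n_0$ are fully renormalizable.

**The symbols are bounded.** The models $B_n$ stay in a compact set, so the numbers $\Phi(v_j)-\Phi(v_0)$ are bounded. The points $\Phi(v_j)-m_j$ lie in $\Sigma$ and project to critical values of $f_{n+1}$. Their mutual hyperbolic distances in $\Sigma$ are thus at most $\Delta$. Since $\Sigma$ contains no disc of radius greater than $1/2$, their Euclidean distances are bounded too. Hence the differences $m_j-m_0$ are bounded.

Extend the sequence of symbols to the past in any bounded way, and apply Theorem 1.5. This proves Theorem 1.7. ∎

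*Proof of Corollary 1.8.* By uniqueness in Theorem 1.5, periodic sequences of types and symbols give periodic points.

Conversely, a periodic orbit has bounded type, so Theorem 1.7 applies to it. The pair formed by $f_n$ and its type takes finitely many values. It determines the symbol and the next pair. So types and symbols are eventually periodic, and the orbit is the one given by Theorem 1.5. There are countably many periodic sequences.

Finally take $\mathbf d=(2,\dots,2)$ of length $k\ge2$. Each constant sequence $m$ gives a fixed point. Different symbols give different fixed points, since the map and its type determine the symbol.

If the $m_j$ are pairwise distinct, then the $\Phi(v_j)$ lie in distinct translates of $\Sigma$, so the $v_j$ are distinct. The fixed point is its own renormalization, so it has at most $k$ critical values on its whole domain. It therefore has exactly $k$. ∎
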